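\documentclass[11pt]{amsart}
\usepackage[left=1.3in, right=1.3in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lm}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rk}{Remark}[section]
\def\Diff{\mathrm{Diff}}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\eps{\varepsilon}
\def\al{\alpha}
\def\G{\Gamma}
\def\brho{\boldsymbol{\rho}}
\def\ent{\mathrm{ent}}
\def\cI{\mathcal I}
\def\cJ{\mathcal J}
\def\cF{\mathcal F}
\def\cC{\mathcal C}
\def\cK{\mathcal K}
\def\cN{\mathcal N}
\def\cV{\mathcal V}
\def\cE{\mathcal E}
\def\bI{\mathbf I}
\def\bK{\mathbf K}

\title[ABC group actions without Anosov elements]{Global rigidity of abelian-by-cyclic group actions without an Anosov hypothesis}
\author{Claude}
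\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study smooth actions of abelian-by-cyclic groups $\Z\ltimes\Z^k$ that are modeled on the affine action on $\T^N$ generated by a hyperbolic automorphism and translations. The translations are subject to an explicit nondegeneracy condition, which allows Liouville vectors. We first show that a $C^\infty$ action on a closed manifold $M$ can be semi-conjugate to the model only if $\dim M\geq N$. Next, we show that when $\dim M=N$, every semi-conjugacy is a $C^\infty$ covering map. We deduce, in every dimension, global rigidity theorems whose hypotheses involve only homotopy classes and rotation data. No element is assumed to be Anosov or close to a linear map, and no invariant volume is assumed. The method combines an entropy argument along flags in Pesin unstable manifolds with an a priori estimate for high derivatives.
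\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider three diffeomorphisms $f,T_1,T_2$ of $\T^2$ subject to the relations
$$fT_1f^{-1}=T_1^2T_2,\qquad fT_2f^{-1}=T_1T_2,\qquad T_1T_2=T_2T_1.$$
For every $t\in\R$ there is an affine solution, in which $f(x,y)=(2x+y,x+y)$ and $T_i$ is the translation by $te_i$. Wilkinson and Xue \cite{WX} proposed to find all the other solutions. The global rigidity theorems for this problem begin by assuming that $f$ is Anosov. We show that this assumption can be derived from the relations. Suppose only that $f,T_1,T_2$ are $C^\infty$ and homotopic to the affine solution, and that for one ergodic invariant measure of the group, $T_i$ has rotation vector $te_i$ with $t\notin\mathbb Q(\sqrt5)$. Then the triple is $C^\infty$ conjugate to the affine one.

Our results concern all dimensions and arbitrary closed manifolds. Given a hyperbolic matrix $B\in\mathrm{GL}(k,\Z)$, we consider the \emph{abelian-by-cyclic} (ABC) group
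$$\G_B=\Z\ltimes_B\Z^k=\langle g_0,\ g^p\ (p\in\Z^k)\ |\ g^pg^{p'}=g^{p+p'},\ \ g_0g^pg_0^{-1}=g^{Bp}\rangle .$$
Throughout, $M$ is a closed connected manifold. For an action $\al\colon\G_B\to\Diff^\infty(M)$ we write $f=\al(g_0)$, $T^p=\al(g^p)$ and $T_i=T^{e_i}$. We start with the models.

\subsection{The affine actions of $\G_B$}
Let $A\in \mathrm{GL}(N,\Z)$ be hyperbolic, and let $\brho$ be a real $N\times k$ matrix with
\begin{equation}\label{EqCommute}
A\brho=\brho B\mod \Z^{N\times k}.
\end{equation}
Then $g_0\mapsto A$ and $g^p\mapsto(z\mapsto z+\brho p)$ define an action $\bar\al(A,\brho)$ on $\T^N$. Let $\R^k=U^+\oplus U^-$ and $\R^N=E_A^+\oplus E_A^-$ be the splittings into the expanding and contracting subspaces of $B$ and of $A$. We also use the $B$-invariant subspaces
$$U_0^\pm=\Big\{u\in U^\pm\ :\ \sup_{n\geq0}\|A^{\mp n}|_{E_A^\pm}\|\,|B^{\pm n}u|<\infty\Big\}.$$
When $B=A$ is diagonalizable, these are the weakest unstable and stable subspaces.

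\begin{Def}
The matrix $\brho$ is \emph{nondegenerate} if each of the two sets $\{(u,\brho u): u\in U^\pm\}$ is dense in $\T^k\times\T^N$. It is \emph{strongly nondegenerate} if the same holds with $U_0^\pm$ in place of $U^\pm$.
\end{Def}

These conditions involve no rate of approximation, as the next proposition shows.

\begin{Prop}\label{PropAffine}
\begin{enumerate}
\item The matrix $\brho$ is nondegenerate if and only if for every $n\in\Z^N\setminus\{0\}$, the point $\brho^{\mathsf t}n\in\T^k$ lies on neither the stable nor the unstable manifold of $0$ under $B^{\mathsf t}$.
\item Let $B=A\oplus\cdots\oplus A$. If $t\in\R$ is outside the splitting field of the characteristic polynomial of $A$, then $(t\,\mathrm{Id},0,\ldots,0)$ is nondegenerate. So is almost every solution of \eqref{EqCommute}. If $A$ is irreducible over $\mathbb Q$, both statements hold for strong nondegeneracy.
\end{enumerate}
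\end{Prop}

For comparison, $\brho\Z^k$ is dense in $\T^N$ exactly when the points $\brho^{\mathsf t}n$ in (1) are nonzero.

\subsection{Global rigidity}
Wilkinson and Xue \cite{WX} proved local rigidity of the affine actions under a Diophantine condition. They also obtained a topological conjugacy when $f$ is Anosov and the $T^p$ have slow oscillation. For groups of large rank and rotation vectors in a set of full measure, they showed that the conjugacy is smooth if $N=2$. For $N>2$ they showed that it is $C^{1+\nu}$, provided that $A$ has simple real spectrum and $f$ is $C^1$ close to $A$. On $\T^2$, Hurtado and Xue \cite{HX} removed the oscillation hypothesis. They proved smoothness for faithful area-preserving actions, and also for almost every rotation matrix. They too assume that $f$ is Anosov, and they raise the problem of removing this assumption. For the related groups $\Z\ltimes\R$, see Liu \cite{Li} for local rigidity and Dong and Shi \cite{DS} for global rigidity on $\T^2$.

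An Anosov element is also assumed in the smooth rigidity theorems for higher rank abelian groups \cite{RHW} and lattices \cite{BRHW} acting on tori. Without it, one has measurable rigidity for abelian actions of maximal rank \cite{KK,KRH}. A semi-conjugacy between such actions need not be locally injective, since one can blow up a finite orbit \cite{KL}. We show that for nondegenerate ABC actions no modification of any kind is possible.

\subsubsection{Semi-conjugacies}
Our main result is the following.

\begin{Thm}\label{ThmMain}
Let $\brho$ be nondegenerate and let $\al\colon\G_B\to\Diff^\infty(M)$ be an action. Suppose that there are a nonempty compact invariant set $\Lambda\subset M$ and a continuous map $h\colon\Lambda\to\T^N$ with $h\circ\al=\bar\al(A,\brho)\circ h$. Then:
\begin{enumerate}
\item for every ergodic $\al$-invariant probability measure on $\Lambda$, the Lyapunov spectrum of $f$ contains that of $A$, with multiplicities; in particular $\dim M\geq N$;
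\item if $\dim M=N$, then $\Lambda=M$ and $h$ is a $C^\infty$ covering map; in particular $M$ is diffeomorphic to $\T^N$ and $\al$ is $C^\infty$ conjugate to an affine action.
\end{enumerate}
\end{Thm}

Here a $C^\infty$ covering map is understood to be a local diffeomorphism.

\begin{Rk}
Both conclusions fail for $\brho=0$. Every hyperbolic automorphism of $\T^N$ is a factor of a horseshoe in a surface, and also of every diffeomorphism of $\T^N$ homotopic to it.
\end{Rk}

\subsubsection{Homotopy data}
We next replace the semi-conjugacy by topological data. We say that $\al$ has \emph{linear data} $A$ if there is a continuous map $\pi\colon M\to\T^N$ such that $\pi\circ f$ is homotopic to $A\circ\pi$ and each $\pi\circ T^p$ is homotopic to $\pi$. This is a condition on the action on $H^1(M,\Z)$. Choose continuous functions $\Delta(p,\cdot)\colon M\to\R^N$ with
$$\pi(T^px)=\pi(x)+\Delta(p,x)\mod\Z^N.$$

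\begin{Def}
\begin{enumerate}
\item Following \cite{WX}, the action has \emph{$c$-slow oscillation} if $\mathrm{diam}\,\Delta(p,M)=O(|p|^c)$.
\item The \emph{rotation matrix} of an $\al$-invariant probability measure $\mu$ has columns $\int\Delta(e_i,\cdot)\,d\mu$. It is defined modulo $\Z^{N\times k}$.
\item The measure $\mu$ has \emph{constant rotation} if for each $i$, the Birkhoff averages of $\Delta(e_i,\cdot)$ under $T_i$ converge $\mu$-a.e. to a constant.
\end{enumerate}
\end{Def}

Invariant measures exist because $\G_B$ is amenable. Writing $\mathrm{sr}$ for the spectral radius, put
$$c_0=\min_{\pm}\frac{-\log \mathrm{sr}(A^{\mp1}|_{E_A^\pm})}{\log\mathrm{sr}(B^{\pm1})}.$$

\begin{Thm}\label{ThmHomotopy}
Let $\al\colon\G_B\to\Diff^\infty(M)$ have hyperbolic linear data $A$, and let $\mu$ be an invariant probability measure with rotation matrix $\brho$. Assume one of the following:
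\begin{enumerate}
\item $\brho$ is nondegenerate and $\al$ has $c$-slow oscillation for some $0\leq c<c_0$;
\item $\brho$ is strongly nondegenerate and $\mu$ has constant rotation.
\end{enumerate}
Then $\dim M\geq N$. If $\dim M=N$, then $\pi$ is homotopic to a $C^\infty$ covering map $h$ with $h\circ\al=\bar\al(A,\brho)\circ h$.
\end{Thm}

For $C^\infty$ actions, case (1) should be compared with Theorems 1.8 and 1.9 of \cite{WX}. It requires no Anosov element, closeness to $A$, simple spectrum or large rank, and the conjugacy is $C^\infty$ in all dimensions. Case (2) requires no oscillation bound either. In particular, an exotic torus $M$ of dimension $N$ carries no such action. In the following situation a single rotation matrix determines the action.

\begin{Cor}\label{CorMain}
Let $A\in\mathrm{GL}(N,\Z)$ be hyperbolic and irreducible, with eigenvalues of distinct moduli, and let $B=A$. Let $\brho$ be strongly nondegenerate, as is almost every solution of \eqref{EqCommute}. If $\al\colon\G_A\to\Diff^\infty(\T^N)$ is homotopic to $\bar\al(A,\brho)$ and has an ergodic invariant measure with rotation matrix $\brho$, then $\al$ is $C^\infty$ conjugate to $\bar\al(A,\brho)$.
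\end{Cor}

Our methods leave the following open.

{\bf Question:} {\it Does case $(2)$ of Theorem \ref{ThmHomotopy} hold for every nondegenerate $\brho$?}

We now describe the proof. After suspension, $U^+$ acts along Pesin unstable manifolds and preserves the increments of $h$. If it acted isometrically, an argument of Katok and Spatzier \cite{KSp} would show that $h$ is affine along these manifolds. In fact it may shear them and rescale them by unbounded factors, and $h$ could a priori behave like a Peano curve. We pass to an extension carrying a complete invariant flag and treat one quotient line at a time, which hides the shear. The key step, Proposition \ref{PropMain}, shows that each line accounts for at most one dimension of the torus. Its proof finds an invariant unit of length on the line: the scale at which the position on the line reveals the value of $h$. It draws on the transverse entropy of Ledrappier and Young \cite{LY2} and on the magnification of measures as in Furstenberg \cite{Fu} and Hochman \cite{Ho}. When $\dim M=N$, we conclude that $h$ has a smooth inverse along almost every leaf. An a priori estimate then makes this smoothness uniform.

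Section \ref{SSuspension} reduces our results to a theorem on actions of $\Z\ltimes\R^k$ and constructs the semi-conjugacy. Section \ref{SPrelim} collects tools from nonuniformly hyperbolic dynamics, and Section \ref{SFlag} proves the key proposition. Section \ref{SRegularity} gives the dimension bound and the regularity, and Section \ref{SProofs} completes the proofs. The appendices contain an equidistribution lemma and the proof of Proposition \ref{PropAffine}.

\section{The suspension and the common semi-conjugacy}\label{SSuspension}

\subsection{The suspension}
Given $\al$, let $X$ be the quotient of $\R^k\times M$ by $(t,x)\sim(t-p,T^px)$, $p\in\Z^k$. It is an $M$-bundle over $\T^k$. The formulas
$$w[t,x]=[t+w,x]\quad(w\in\R^k),\qquad a[t,x]=[Bt,fx]$$
define a smooth action of $\Z\ltimes_B\R^k$ on $X$. An $\al$-invariant measure $\mu$ gives an invariant measure $\hat\mu$, which is locally $dt\times\mu$. The map $[t,z]\mapsto(t,z+\brho t)$ identifies the suspension of $\bar\al(A,\brho)$ with $\T^{k+N}$. There $a$ acts by the hyperbolic automorphism $L$ and $w$ acts by the translation $\iota(w)$, where
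\begin{equation}\label{EqModel}
L(t,z)=(Bt,\ Az-(A\brho-\brho B)t),\qquad\iota(w)=(w,\brho w).
\end{equation}
All our results come from the next theorem, applied with $k+N$ in place of $N$.

\begin{Thm}\label{ThmFlow}
Let $B$ be a linear automorphism of a finite dimensional real vector space $U=U^+\oplus U^-$ that expands $U^+$ and contracts $U^-$. Let $G=\Z\ltimes_BU$ act smoothly on a closed connected manifold $X$, and let $a$ be the generator of $\Z$. Let $L$ be a hyperbolic automorphism of $\T^N$, and let $\iota\colon U\to\R^N$ be linear, with $L\iota=\iota B$ and with each of $\iota(U^\pm)$ dense in $\T^N$. Suppose that $\Lambda\subset X$ is nonempty, compact and invariant, and that $h\colon\Lambda\to\T^N$ is continuous with
$$h(ax)=Lh(x),\qquad h(ux)=h(x)+\iota(u),\quad u\in U.$$
Then:
\begin{enumerate}
\item for every ergodic $G$-invariant probability measure on $\Lambda$, the Lyapunov spectrum of $a$ contains that of $L$, with multiplicities;
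\item if $\dim X=N$, then $\Lambda=X$ and $h$ is a $C^\infty$ covering map.
\end{enumerate}
\end{Thm}

\subsection{The existence of the semi-conjugacy}
The next proposition combines the construction of Franks \cite{Fr} with the rescaling argument of \cite[Section 3]{WX}.

\begin{Prop}\label{PropSemi}
Under the hypotheses of Theorem \ref{ThmHomotopy}, $\brho$ satisfies \eqref{EqCommute}. There is a continuous map $\hat h\colon X\to\T^{k+N}$ over the identity of $\T^k$, homotopic to $\pi$ on the fiber $M$, such that
$$\hat h\circ a=L\circ\hat h,\qquad \hat h(wy)=\hat h(y)+\iota(w)+(0,D(w,y)).$$
Here $D\colon\R^k\times X\to\R^N$ is a continuous cocycle with zero $\hat\mu$-mean. Moreover $D(u,\cdot)=0$ on $\mathrm{supp}\,\hat\mu$, for $u\in U^\pm$ in case $(1)$ and for $u\in U_0^\pm$ in case $(2)$.
\end{Prop}

\begin{proof}
Since $A$ is hyperbolic, the operator $\varphi\mapsto\varphi\circ f-A\varphi$ is invertible on $C^0(M,\R^N)$. After a homotopy we may therefore assume that $\pi\circ f=A\circ\pi$. This changes $\Delta$ by a bounded coboundary, so the hypotheses persist.

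The function $\Delta(e_i,T_jx)+\Delta(e_j,x)-\Delta(e_j,T_ix)-\Delta(e_i,x)$ is continuous, integer valued and has zero mean, so it vanishes. Hence $\Delta$ can be chosen to be a cocycle. Similarly, $\Delta(Bp,fx)-A\Delta(p,x)$ is a constant integer vector, equal to its mean $(\brho B-A\brho)p$. This gives \eqref{EqCommute}. It also shows that $\Delta_0(p,x):=\Delta(p,x)-\brho p$ satisfies $\Delta_0(Bp,fx)=A\Delta_0(p,x)$.

Choose $\chi\in C_c(\R^k)$ whose integer translates sum to $1$. The function $\psi(t,x)=\sum_p\chi(t-p)\Delta_0(p,x)$ satisfies
\begin{equation}\label{EqPsi}
\psi(t,x)-\psi(t-p,T^px)=\Delta_0(p,x).
\end{equation}
Thus $\psi(Bt,fx)-A\psi(t,x)$ descends to $X$. By the hyperbolicity of $A$ again, we can add to $\psi$ a continuous function on $X$ so that $\psi(Bt,fx)=A\psi(t,x)$. Put
$$\hat h[t,x]=(t,\ \pi(x)+\brho t+\psi(t,x)),\qquad D(w,[t,x])=\psi(t+w,x)-\psi(t,x).$$
These satisfy the two stated identities, and $D(Bw,ay)=AD(w,y)$. By \eqref{EqPsi}, for $t\in[0,1]^k$ we have $D(w,[t,x])=\Delta_0(p,x)+O(1)$, where $p$ is a lattice point nearest to $w$. So the mean of $D(w,\cdot)$ is additive and bounded in $w$, hence zero. In case (1) we get $\|D(w,\cdot)\|_{L^1}=O(1+|w|^c)$. In case (2) we get $\|D(w,\cdot)\|_{L^1}=o(|w|)$, by the cocycle identity and the $L^1$ ergodic theorem for each $T_i$.

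Let $D^\pm$ be the components of $D$ in $E_A^\pm$, and let $u\in U^+$. Then $D^-(u,y)=A^nD^-(B^{-n}u,a^{-n}y)\to0$ as $n\to\infty$. Also
$$\|D^+(u,\cdot)\|_{L^1}\leq\|A^{-n}|_{E_A^+}\|\,\|D^+(B^nu,\cdot)\|_{L^1}.$$
The right side tends to zero in case (1), and in case (2) when $u\in U_0^+$. The argument for $U^-$ is symmetric.
\end{proof}

\section{Preliminaries: nonuniformly hyperbolic dynamics}\label{SPrelim}

In Sections \ref{SPrelim}--\ref{SRegularity} we work in the setting of Theorem \ref{ThmFlow}. Let $E^u\oplus E^s$ be the hyperbolic splitting of $L$, and fix a Euclidean norm with $\|L^{-1}|_{E^u}\|\leq\theta<1$. We write $\ent$ for Kolmogorov--Sinai entropy, so that $\ent(L)=\log|\det L|_{E^u}|$.

Let $\mu$ be an ergodic $G$-invariant probability measure on $\Lambda$. It is ergodic for $a$ by Mautner's argument: $a^{\mp n}ua^{\pm n}\to0$ for $u\in U^\pm$, so $a$-invariant functions are $U$-invariant. The measure $h_*\mu$ is invariant under a dense group of translations, so it is Haar measure. Hence $\mu$ has positive entropy. Let $W^u(x)$ be the Pesin unstable manifold, let $V_x=T_xW^u(x)$, and let $d=\dim V_x\geq1$.

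Until Section \ref{SSFibers}, the letter $u$ denotes an element of $U^+$. It maps each unstable manifold to itself, because $a^{-n}u=(B^{-n}u)a^{-n}$. If $x,x'\in\Lambda$ lie on one unstable manifold, then $L^{-n}(h(x')-h(x))\to0$. So there is a unique vector $v(x,x')\in E^u$ with $h(x')=h(x)+v(x,x')$. It is an additive cocycle, continuous along leaves, and
\begin{equation}\label{Eqv}
v(ax,ax')=Lv(x,x'),\qquad v(ux,ux')=v(x,x').
\end{equation}

We will use the following standard fact. If $g$ is measurable and $g\circ a-g$ is bounded on one side by an integrable function, then $g\circ a-g$ is integrable with mean zero, and $g(a^nx)/n\to0$ a.e.

\subsection{Increasing partitions}
For a measurable partition $\xi$ put $\xi_n=a^{-n}\xi$. We call $\xi$ \emph{increasing} if $\xi_1$ refines $\xi_0$, and \emph{generating} if $\bigvee_n\xi_n$ is the partition into points. Atoms always carry their conditional measures.

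\begin{Lm}[\cite{LS}; \cite{LY1}, Lemmas 3.1.1, 3.2.1 and Corollary 5.3]\label{LmLY}
There is an increasing generating partition $\xi$ with $H(\xi_1|\xi_0)=\ent(a,\mu)$ and the following properties for a.e. $x$. The atom $\xi(x)$ is a relatively compact neighborhood of $x$ in $W^u(x)$, the atoms $\xi_{-\tau}(x)$, $\tau\geq0$, exhaust $W^u(x)$, and $|v(x,\cdot)|\leq1$ on $\xi(x)\cap\Lambda$.
\end{Lm}

For the last property, one joins the usual partition with the past of a fine finite partition whose boundary has $\eps$-neighborhoods of measure $O(\eps)$.

\begin{Lm}\label{LmEntropy}
Let $\xi$ be an increasing generating partition for an automorphism $a$ of a standard probability space, with $H(\xi_1|\xi_0)<\infty$.
\begin{enumerate}
\item Let $\xi'$ refine $\xi$, with $\xi'_1=\xi'_0\vee\xi_1$. Then $H(\xi_n|\xi'_0)=nH(\xi_1|\xi'_0)$. If $H(\xi_1|\xi'_0)=H(\xi_1|\xi_0)$, then $\xi'=\xi$.
\item Suppose that $H(\xi_1|\xi_0)=\ent(a)$. Then $H(\xi_1|\xi_0\vee\cJ)=\ent(a)-\ent(a,\cJ)$ for every invariant $\sigma$-algebra $\cJ$.
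\end{enumerate}
\end{Lm}

\begin{proof}
(1) The formula is the chain rule. In the case of equality, $\xi'_0$ is independent of every $\xi_n$ conditionally on $\xi_0$. Since $\xi$ generates, $\xi'_0=\xi_0$.

(2) For a finite partition $\mathcal R$ write $\mathcal R^n=\bigvee_{0\leq l<n}a^{-l}\mathcal R$. We have
$$n\,\ent(a)=H(\xi_n|\xi_0)\leq H(\mathcal R^n)+\sum_{0\leq l<n}H(\xi_{l+1}|\xi_l\vee\mathcal R^n).$$
Divide by $n$, let $n\to\infty$, and then let $\mathcal R$ increase to $\cJ$. Martingale convergence gives the inequality $\geq$. For the converse, choose a finite $\mathcal R$ with $H(\xi_1|\xi_0\vee\mathcal R)<\eps$. Then $nH(\xi_1|\xi_0\vee\cJ)\leq H(\mathcal R^n|\cJ)+n\eps$, and the Abramov--Rokhlin formula gives $\leq$.
\end{proof}

\subsection{Normal forms}
Give weight $\chi$ to a linear coordinate on the Oseledets subspace of $V_x$ with exponent $\chi$. The weight of a monomial is the sum of the weights of its factors. A polynomial diffeomorphism $V_x\to V_{x'}$ is \emph{sub-resonance} if it pulls back each coordinate of weight $\chi$ to a combination of monomials of weight at most $\chi$. We allow constant terms. Such maps are closed under composition and inversion. In Oseledets blocks $(w_1,w_2,\ldots)$, ordered by decreasing exponent, they have the form
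\begin{equation}\label{EqSubres}
w_i\mapsto A_iw_i+(\text{a polynomial in }w_{i+1},w_{i+2},\ldots).
\end{equation}
We call the collection of linear maps $(A_i)$ the \emph{graded part}.

\begin{Thm}[Kalinin--Sadovskaya \cite{KS}, Theorems 2.3, 2.5 and Corollary 2.4]\label{ThmKS}
Let $a$ be a $C^\infty$ diffeomorphism preserving a compactly supported ergodic measure. There is a measurable family of $C^\infty$ diffeomorphisms $H_x\colon W^u(x)\to V_x$, with $H_x(x)=0$, $D_xH_x=\mathrm{Id}$ and tempered local bounds, such that $H_{ax}\,a\,H_x^{-1}$ and $H_{x'}H_x^{-1}$, $x'\in W^u(x)$, are sub-resonance. The family is unique up to sub-resonance maps. If $g$ is a $C^\infty$ measure-preserving diffeomorphism commuting with $a$, then $H_{gx}\,g\,H_x^{-1}$ is sub-resonance.
\end{Thm}

We call the graded part of $H_{x'}H_x^{-1}$ the \emph{parallel transport} from $x$ to $x'$.

\begin{Lm}\label{LmU}
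For a.e. $x$ and all $u\in U^+$, the map $H_x\,u\,H_x^{-1}$ is sub-resonance, and its graded part is the identity.
\end{Lm}

\begin{proof}
Apply Theorem \ref{ThmKS} to $a\times B$ on $X\times U^+$ with the measure $\mu\times\delta_0$. By uniqueness we may use the coordinates $H_x\times\mathrm{id}$. The diffeomorphism $(x,u)\mapsto(ux,u)$ commutes with $a\times B$ and fixes $X\times\{0\}$ pointwise. So $(w,u)\mapsto(H_x(uH_x^{-1}w),u)$ is sub-resonance. It is the identity on $u=0$, and the coordinates of $u$ have positive weights. Hence for fixed $u$, a coordinate of weight $\chi$ is changed only by monomials in $w$ of weight less than $\chi$.
\end{proof}

\subsection{The flag extension}
Let $Y$ be the set of pairs $y=(x,F)$, where $F$ consists of a complete flag of oriented subspaces in each Oseledets block of $V_x$. The map $a$ acts on $Y$ through its graded part. Parallel transport lifts the unstable manifolds to leaves in $Y$. By Lemma \ref{LmU}, $u$ acts on $Y$ by moving points along these leaves. We keep the notation $\xi$, $h$, $v$ for the lifted objects; thus an atom of $\xi$ in $Y$ lies in one leaf. The measure below is a $u$-state in the sense of \cite{AV}.

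\begin{Lm}\label{LmFlag}
There is a probability measure $m$ on $Y$ over $\mu$, invariant under $a$ and $U^+$ and ergodic for $a$, whose conditional measures on atoms of $\xi$ project to those of $\mu$. It satisfies $H_m(\xi_1|\xi_0)=\ent(a,m)=\ent(a,\mu)$.
\end{Lm}

\begin{proof}
Trivialize $Y\to X$ measurably so that parallel transport within atoms of $\xi$ is the identity. Consider the measures $\int\delta_x\times m_x\,d\mu(x)$ for which $x\mapsto m_x$ is $\xi$-measurable. They form a convex weak-$*$ compact set, which $a$ maps continuously into itself because $\xi$ is increasing. Let $m$ be an extreme fixed point. Its conditional measures are as stated. The lifted partition is increasing and generating, so every $a$-invariant set is $\xi$-measurable. Extremality then gives ergodicity. By invariance, $m_x$ is parallel on the atoms of each $\xi_{-\tau}$. Since $u$ preserves $\mu$, it preserves $m$.

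It remains to see that the extension has zero relative entropy. The flag manifold has arbitrarily fine finite partitions defined by the signs of linear functions of Pl\"ucker coordinates. The pullbacks of such a partition by $n$ linear maps have a common refinement with polynomially many cells, by the usual bound for hyperplane arrangements. So the relative entropy vanishes.
\end{proof}

\section{Elliptic regularity along an invariant flag}\label{SFlag}

\subsection{The filtration of the unstable leaves}
A point $y=(x,F)$ determines a flag $0=V_0(y)\subset\cdots\subset V_d(y)=V_x$ of oriented subspaces, in which faster blocks come first. Let $W_j(y)$ be the lift of $H_x^{-1}V_j(y)$ through $y$. By \eqref{EqSubres}, the $W_j$ are subfoliations of the leaves, preserved by $a$ and $U^+$. For $y'\in W_j(y)$ over $x'$, let $c_j(y,y')$ be the class of $H_x(x')$ in $V_j(y)/V_{j-1}(y)$. We identify this quotient with $\R$ by its orientation and the Riemannian metric. The level sets of $c_j(y,\cdot)$ are leaves of $W_{j-1}$, and
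\begin{equation}\label{Eqc}
\begin{gathered}
c_j(y,y'')=c_j(y,y')+J_j(y,y')\,c_j(y',y''),\\
c_j(ay,ay')=\beta_j(y)\,c_j(y,y'),\qquad c_j(uy,uy')=s_j(u,y)\,c_j(y,y'),
\end{gathered}
\end{equation}
with positive factors $J_j,\beta_j,s_j$. The numbers $\chi_j=\int\log\beta_j\,dm$ are the positive Lyapunov exponents of $\mu$, with multiplicities. The group relation gives
\begin{equation}\label{Eqs}
s_j(Bu,ay)\,\beta_j(y)=\beta_j(uy)\,s_j(u,y).
\end{equation}

Let $\cI$ be the $\sigma$-algebra of $U^+$-invariant subsets of $Y$. It is invariant under $a$. Let $\eta^j$ be the common refinement of $\xi$, of $\cI$, and of the partition into leaves of $W_j$. This is a measurable partition, since in the coordinates $H_x$ the leaves of $W_j$ are parallel affine subspaces. It is increasing and generating, and $\eta^j_1=\eta^j_0\vee\xi_1$. The sets
$$Y_\tau(u)=\{y:\ uy\in\xi_{-\tau}(y)\}$$
increase to a set of full measure as $\tau\to\infty$. Directly from the definitions,
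\begin{equation}\label{EqAgree}
\text{the partitions }\eta^j_{-\tau}\text{ and }u^{-1}\eta^j_{-\tau}\text{ agree on }Y_\tau(u).
\end{equation}

Let $E_j(y)\subset E^u$ be the span of the essential range of $v(y,\cdot)$ on $\eta^j_n(y)$. These spans decrease with $n$, and by \eqref{Eqv} their mean dimension does not depend on $n$. So $E_j(y)$ is independent of $n\in\Z$, and $E_j(ay)=LE_j(y)$. Letting $\tau\to\infty$ in \eqref{EqAgree} gives $E_j(y)\subset E_j(uy)$, and then equality, so $E_j$ is $\cI$-measurable. We have $0=E_0\subset E_1\subset\cdots\subset E_d$.

\begin{Prop}\label{PropMain}
For each $j$ we have $\dim E_j/E_{j-1}\leq1$. If equality holds, then for a.e. $y$, the class of $v(y,\cdot)$ modulo $E_{j-1}(y)$ is a nonzero constant multiple of $c_j(y,\cdot)$ almost everywhere on $\eta^j(y)$.
\end{Prop}

The proof occupies the rest of this section. Fix $j$ with $p:=\dim E_j/E_{j-1}\geq1$, and drop the index $j$. Identify $E_j(y)/E_{j-1}(y)$ isometrically and $\cI$-measurably with $\R^p$. Let $\bar v\in\R^p$ be the class of $v$, and let $L_n(y)$ be the cocycle induced by $L^n$. It is $\cI$-measurable, $L_1$ is bounded, and $\|L_1^{-1}\|\leq\theta$. By the definition of $E_{j-1}$,
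\begin{equation}\label{EqFunction}
\bar v(y,\cdot)\text{ is a measurable function of }c(y,\cdot)\text{ on }\eta(y).
\end{equation}

In particular, the essential diameter of $c(y,\eta(y))$ is positive, and it is finite by Lemma \ref{LmLY}. We divide $c(y,\cdot)$ by it, which preserves the form of \eqref{Eqc}. Now $J=1$ on atoms of $\eta$. The essential diameter of $c(y,\eta_n(y))$ is
$$t_n(y)=\big(\beta(y)\cdots\beta(a^{n-1}y)\big)^{-1},$$
which is therefore $\eta_n$-measurable and at most $1$. The new function $\log\beta$ is nonnegative and cohomologous to the old one, so it is integrable with mean $\chi_j>0$.

\subsection{Random grids and transverse entropy}
We discretize $\R\times\R^p$ in a way that respects \eqref{Eqc}.

On $\R$ choose a nested system of partitions into intervals of lengths $2^{l+\omega}$, $l\in\Z$, with $\omega\in[0,1)$ and all offsets uniformly distributed. Its law is invariant under increasing affine maps. Let $\bI_t$ be the partition with length in $(t/2,t]$, and let $I(t)$ be its interval containing $0$.

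On $\R^p$ choose, independently for each $l\in\Z$, a uniformly translated grid $\mathbf G_l$ of unit cubes. Put $\bK_n=\bigvee_{l\leq n}L_l(y)^{-1}\mathbf G_l$, and let $K(n)$ be its cell containing $0$. The law of $(\bK_n)$ is translation invariant and equivariant under $a$. For $n\geq0$, cells of $\bK_n$ have diameter at most $\sqrt p\,\theta^n$, and a cell of $\bK_0$ contains at most $C^n$ of them. For $l\leq0$, the $l$-th grid cuts a given bounded set with probability $O(\theta^{|l|})$. Hence $K(0)$ is a.s. a neighborhood of $0$, and the logarithm of the number of cells of $\bK_0$ meeting a given bounded set has bounded expectation.

The grids are chosen independently of each other and of $y$. The symbol $\E$ denotes expectation over $y$ and the grids. All entropies below are conditioned on the grids.

We will repeatedly use the following observation. As $y$ varies in an atom of $\eta_{-\tau}$, the maps $(c,\bar v)(y,\cdot)$ change by affine maps that preserve the law of the grids. \emph{So we may regard the grids as chosen once for the whole atom, and $y$ as an independent random point of the atom.}

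In this way the grids define partitions of the atoms of $\eta_0$. Let $\cK_n$ record the cell of $\bK_n$. Let $\ell_n(y)$ be the number of dyadic steps from $\bI_1$ to $\bI_{t_n(y)}$. Let $\cC_n$ record $\ell_n$ together with the interval of $\bI_{t_n}$. Since $\E\ell_n=O(n)$, and $c$ and $\bar v$ are bounded on atoms of $\eta_0$, we have
\begin{equation}\label{EqBounded}
H(\ell_n)=O(\log n),\qquad H(\cC_n\vee\cK_n|\eta_n)=H(\cC_0\vee\cK_0|\eta_0)<\infty .
\end{equation}
Write $\eta_0\vee c$ and $\eta_0\vee\bar v$ for the refinements of $\eta_0$ by level sets, and put
$$e=H(\eta_1|\eta_0)-H(\eta_1|\eta_0\vee c),\qquad e'=H(\eta_1|\eta_0)-H(\eta_1|\eta_0\vee\bar v).$$
Since $p\geq1$, Lemma \ref{LmEntropy}(1) gives $e'>0$.

\begin{Lm}\label{LmRates}
As $n\to\infty$:
\begin{enumerate}
\item $H(\cC_n\vee\cK_n|\eta_0)\leq ne+o(n)$;
\item $H(\cC_n|\eta_0)\geq ne-o(n)$;
\item $H(\cK_n|\eta_0)\geq ne'-o(n)$.
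\end{enumerate}
\end{Lm}

\begin{proof}
We have
$$H(\cC_n\vee\cK_n|\eta_0)=H(\eta_n|\eta_0)+H(\cC_n\vee\cK_n|\eta_n)-H(\eta_n|\eta_0\vee\cC_n\vee\cK_n).$$
By \eqref{EqFunction}, $\cC_n\vee\cK_n$ is determined by $\eta_0\vee c$ and $\ell_n$. So the last entropy is at least $H(\eta_n|\eta_0\vee c)-H(\ell_n)$. Now (1) follows from \eqref{EqBounded} and Lemma \ref{LmEntropy}(1).

For (2), the chain rule and invariance under $a$ give
$$nH(\eta_1|\eta_0)\leq H(\cC_n|\eta_0)+\sum_{l=1}^{n}H(\eta_1|\eta_0\vee\cC_{l}).$$
For fixed $t$, the partition $\cC_l$ refines $\bI_t$ on the set $\{t_l\leq t\}$, whose measure tends to $1$. An atom of $\eta_0$ meets boundedly many intervals of $\bI_t$. Hence
$$\limsup_{l\to\infty} H(\eta_1|\eta_0\vee\cC_l)\leq H(\eta_1|\eta_0\vee\bI_t),$$
and the right side tends to $H(\eta_1|\eta_0\vee c)$ as $t\to0$. This proves (2). The same computation proves (3), since $\eta_0\vee\cK_l$ increases to $\eta_0\vee\bar v$.
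\end{proof}

For $\tau\geq0$ let $\gamma^\tau_y$ be the image under $(c,\bar v)(y,\cdot)$ of the conditional measure on $\eta_{-\tau}(y)$. For an integer $R\geq1$ define
$$P^\tau(t)=\frac{\gamma_y^\tau(I(t)\times K(R))}{\gamma_y^\tau(I(t)\times K(0))}\in(0,1].$$
This measures how well the value of $c$ at scale $t$ predicts the next $R$ digits of $\bar v$. The next lemma says that the prediction is poor at scale $1$ and good at scale $t_R$.

\begin{Lm}\label{LmTransfer}
As $R\to\infty$:
\begin{enumerate}
\item $\E[-\log P^\tau(1)]\geq Re'-o(R)$, uniformly in $\tau$;
\item $\displaystyle\limsup_{n\to\infty}\frac1n\sum_{\tau<n}\E[-\log P^\tau(t_R)]\leq o(R)$.
\end{enumerate}
\end{Lm}

\begin{proof}
Put $i^\tau(t,n)=-\log\gamma_y^\tau(I(t)\times K(n))$ and $F(\tau)=\E\, i^\tau(1,0)\geq0$. Equivariance under $a$ gives $\E\, i^\tau(t_n,n)=F(\tau+n)$. Taking $\tau=0$, we get $F(n)\leq H(\cC_n\vee\cK_n|\eta_0)\leq ne+o(n)$. By telescoping,
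\begin{equation}\label{EqTelescope}
\limsup_{n\to\infty}\frac1n\sum_{\tau<n}\E[i^\tau(t_R,R)-i^\tau(1,0)]\leq Re.
\end{equation}

Next, choose the grids on atoms of $\eta_{-\tau}$ and condition on $\eta_0\vee\cC_0\vee\cK_0\vee\ell_R$. As $I$ runs over the intervals of $\bI_{t_R}$ in $I(1)$, the ratios $\gamma_y^\tau(I\times K(0))/\gamma_y^\tau(I(1)\times K(0))$ form a probability vector that depends only on the conditioning. Cross entropy is at least entropy. With \eqref{EqBounded} and Lemma \ref{LmRates}(2), this gives
$$\E[i^\tau(t_R,0)-i^\tau(1,0)]\geq H(\cC_R|\eta_0\vee\cC_0\vee\cK_0\vee\ell_R)\geq Re-o(R).$$
Subtracting this from \eqref{EqTelescope} proves (2). In the same way,
$$\E[i^\tau(1,R)-i^\tau(1,0)]\geq H(\cK_R|\eta_0\vee\cC_0\vee\cK_0)\geq Re'-o(R),$$
which is (1).
\end{proof}

\subsection{An invariant unit of length}
\begin{Lm}\label{LmUnit}
There is a measurable function $\sigma>0$ such that for each $u$ we have $\sigma(uy)=s(u,y)\sigma(y)$ almost everywhere.
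\end{Lm}

\begin{proof}
Since $e'>0$, Lemma \ref{LmTransfer} allows us to fix $R$ with
\begin{equation}\label{EqGain}
\liminf_{n\to\infty}\frac1n\sum_{\tau<n}\E[\log P^\tau(t_R)-\log P^\tau(1)]\geq1.
\end{equation}
For $r\in\R$, let $\cE^\tau(y,r)\in[0,1]$ be the mean over the grids of $|P^\tau(\tfrac12\exp r)-P^\tau(\exp r)|^2$. We construct $\sigma$ from a limit of these functions.

{\bf Step 1: the total mass is bounded.} Fix an atom of $\eta_{-\tau}$, grids on it, and a cell of $\bK_0$. For each of its at most $C^R$ subcells in $\bK_R$, the conditional probability of that subcell given the dyadic interval is a martingale in the dyadic level. The number $P^\tau(t)$ is the value of the martingale of the subcell containing $y$. Martingale increments are orthogonal, and these martingales are nonnegative with sum $1$. So the expected sum of all their squared increments is at most $1$. This sum does not depend on the unit of length at $y$. Hence
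\begin{equation}\label{EqEnergy}
\iint\cE^\tau\,dr\,dm\leq\log2.
\end{equation}
Stopping each martingale when it first drops below $\eps$, we also obtain
\begin{equation}\label{EqTail}
\mathrm{Prob}\big(\inf_tP^\tau(t)<\eps\big)\leq C^R\eps.
\end{equation}

{\bf Step 2: some mass stays at bounded scales.} The integrand in \eqref{EqGain} is at most $-\log P^\tau(1)$, which is uniformly integrable by \eqref{EqTail}. It is at most $\delta/\eps$ when $P^\tau(1)\geq\eps$ and $|P^\tau(t_R)-P^\tau(1)|<\delta$. So there is $\delta>0$ such that the event
$$|P^\tau(t_R)-P^\tau(1)|\geq\delta,\qquad t_R\geq\delta$$
has probability at least $\delta$ on average over $\tau<n$, for all large $n$. On this event, one of boundedly many dyadic increments is bounded below. Thus the integral of $\frac1n\sum_{\tau<n}\cE^\tau$ over $Y\times[\log\delta-1,1]$ is bounded below.

By \eqref{EqEnergy}, these averages are bounded in $L^2(m\times dr)$. Let $\cE$ be a weak limit point. It is nonnegative, integrable and nonzero.

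{\bf Step 3: the limit is equivariant.} Fix $u$. Recompute $P^\tau(t)$ with the conditional measure restricted to $Y_\tau(u)$. This changes it by at most the conditional probability of $Y\setminus Y_\tau(u)$ given the atom and the box $I(t)\times K(0)$. By Doob's maximal inequality, the supremum of this error over $t$ tends to zero in probability as $\tau\to\infty$. The same holds for the restriction to $uY_\tau(u)$.

Let $y\in Y_\tau(u)$. By \eqref{Eqv}, \eqref{Eqc} and \eqref{EqAgree}, the first restricted ratio at $(y,t)$ equals the second at $(uy,s(u,y)t)$, provided the dyadic system is dilated by $s(u,y)$. This dilation preserves its law. Hence
$$\sup_r|\cE^\tau(uy,r+\log s(u,y))-\cE^\tau(y,r)|\to0\quad\text{in probability},$$
and so $\cE(uy,r+\log s(u,y))=\cE(y,r)$.

The set $Y'$ where $\cE(y,\cdot)\neq0$ is $U^+$-invariant and has positive measure. On it, let $\log\sigma(y)$ be the least median of the finite measure $\cE(y,r)\,dr$. This solves the equation on $Y'$. By \eqref{Eqs}, the rule $\sigma(ay)=\beta(y)\sigma(y)$ transports a solution on $Y'$ to one on $aY'$. The $U^+$-invariant sets $a^nY'$, $n\geq0$, cover $Y$, and we use at each point the first solution available.
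\end{proof}

\subsection{Proof of Proposition \ref{PropMain}}
Put $w(y,y')=(c(y,y')/\sigma(y),\ \bar v(y,y'))\in\R^{1+p}$. Then $w(uy,uy')=w(y,y')$.

{\bf Claim 1:} {\it The function $w$ is an additive cocycle almost everywhere on each atom of $\eta_{-\tau}$.}

Let $J^*,\beta^*$ be the factors in \eqref{Eqc} for $c/\sigma$. By \eqref{Eqs}, $\beta^*$ is $U^+$-invariant, hence constant on the atom. So $J^*(y,y')=J^*(a^{-n}y,a^{-n}y')$. For $n\geq\tau$ the last two points lie in one atom of $\eta_{n-\tau}$, and the right side equals $\sigma(a^{-n}y')/\sigma(a^{-n}y)$. This tends to $1$ in probability because $\eta$ generates. Thus $J^*=1$.

{\bf Claim 2:} {\it Let $\nu_y^\tau$ be the image under $w(y,\cdot)$ of the conditional measure on $\eta_{-\tau}(y)$. Suitable multiples of $\nu_y^\tau$ converge vaguely to a Radon measure $\nu_y$ with $0\in\mathrm{supp}\,\nu_y$. Moreover $\nu_{uy}$ is proportional to $\nu_y$.}

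Let $\kappa$ be a Gaussian density on $\R^{1+p}$, and give $Y\times\R^{1+p}$ the measure $m\times\kappa\,dz$. By Claim 1, the sets
$$\{(y',z+w(y,y')):\ y'\in\eta_{-\tau}(y)\}$$
form a measurable partition, which gets coarser as $\tau$ grows. The conditional law of the second coordinate at $(y,z)$ is proportional to $\kappa\cdot(\nu_y^\tau+z)$, where $+z$ denotes translation. By the reverse martingale theorem, it converges a.s. to the conditional law given the tail $\sigma$-algebra. This is a probability measure whose support contains $z$ a.s. Choosing a typical $z$ and dividing by $\kappa$ gives $\nu_y$.

The map $(y,z)\mapsto(uy,z)$ preserves the measure. By \eqref{EqAgree}, the partition and its preimage agree on a set whose measure tends to $1$. So the limit laws at $(y,z)$ and $(uy,z)$ coincide, which proves the claim.

The class of $\nu_y$ up to scalars is therefore constant on the atoms of $\eta$. On the other hand, $\nu_{y'}$ is proportional to $\nu_y-w(y,y')$ by Claim 1. Hence for a.e. $y'\in\eta(y)$, the vector $w(y,y')$ belongs to the closed group
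$$S_y=\{z\in\R^{1+p}:\ \nu_y+z\text{ is proportional to }\nu_y\}.$$
Let $Z_y$ be the span of the essential range of $w(y,\cdot)$ on $\eta_n(y)$. As with $E_j$, it is independent of $n$. For large $n$ this range lies in a small neighborhood of $0$, in which $S_y$ coincides with its identity component. That component is a linear subspace, so $Z_y\subset S_y$.

{\bf Claim 3:} {\it For a.e. $y$, the space $Z_y$ contains no nonzero vector of the form $(0,z)$.}

Otherwise, by ergodicity, it contains such a unit vector for a.e. $y$. Let $I$ be the interval $I(t_R)/\sigma(y)$. The boundaries of the random boxes are a.s. $\nu_y$-null, so
$$P^\tau(t_R)\to P^\infty:=\frac{\nu_y(I\times K(R))}{\nu_y(I\times K(0))}\qquad\text{as }\tau\to\infty.$$
The translates of $I\times K(R)$ by multiples of $2\sqrt p\,\theta^R(0,z)$ are disjoint. In at least one of the two directions, each of them has $\nu_y$-measure at least that of $I\times K(R)$. Since $K(0)$ is a neighborhood of $0$, at least $\theta^{-R/2}$ of these lie in $I\times K(0)$, with probability tending to $1$ as $R\to\infty$. In that event $P^\infty\leq\theta^{R/2}$. For large $R$, Fatou's lemma gives
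$$\liminf_{\tau\to\infty}\E[-\log P^\tau(t_R)]\geq\tfrac R4\log\theta^{-1}.$$
This contradicts Lemma \ref{LmTransfer}(2).

By the definition of $E_j$, the space $Z_y$ projects onto $\R^p$. By Claim 3 it projects injectively to $\R$. So $p=1$, and $Z_y$ is the graph of a nonzero linear map. This proves Proposition \ref{PropMain}.\qed

\section{The dimension bound and the regularity of the semi-conjugacy}\label{SRegularity}

\subsection{The dimension bound}
Let $\cF$ be the $\sigma$-algebra generated by $h$. Composed with $h$, each nontrivial character of $\T^N$ is an eigenfunction of $U^+$ with nontrivial eigenvalue, because $\iota(U^+)$ is dense. So $\cF$ is independent of $\cI$.

\begin{Prop}\label{PropDim}
We have $E_d=E^u$. The positive Lyapunov exponents of $L$ occur among $\chi_1,\ldots,\chi_d$, with multiplicities.
\end{Prop}

\begin{proof}
Let $\eta=\eta^d=\xi\vee\cI$. Its refinement by the level sets of $v$ is $\eta\vee\cF$. Lemmas \ref{LmEntropy}(2) and \ref{LmFlag} give
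$$H(\eta_1|\eta_0)-H(\eta_1|\eta_0\vee v)=\ent(a,\cI\vee\cF)-\ent(a,\cI)=\ent(L).$$
The proof of Lemma \ref{LmRates}(3) did not use \eqref{EqFunction}, so it applies to $v$, with grids in $E_d(y)$. It gives $H(\cK_n|\eta_0)\geq n\,\ent(L)-o(n)$.

On the other hand, the image under $L^n$ of the unit ball of $E_d(y)$ meets at most $C|\det L^n|_{E_d(y)}|$ cubes of $\mathbf G_n$. Given the cube, the earlier grids contribute bounded entropy. Hence $\ent(L)\leq\int\log|\det L|_{E_d(y)}|\,dm$. As $L$ expands $E^u/E_d$, this forces $E_d=E^u$.

By Proposition \ref{PropMain}, the distinct spaces among the $E_j(y)$ form a complete invariant flag of $E^u$. So the mean expansion rates of $L$ on the nonzero quotients $E_j/E_{j-1}$ are its positive exponents. On such a quotient $\bar v=\lambda(y)c_j$ with $\lambda(y)\neq0$, and thus $\lambda(ay)\beta_j(y)=L_1(y)\lambda(y)$. The mean expansion rate is therefore $\chi_j$.
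\end{proof}

The same holds for $a^{-1}$ and $U^-$. In the rest of this section we assume that $\dim X=N$. Then every ergodic $G$-invariant measure $\mu$ on $\Lambda$ has exactly the exponents of $L$. In particular it is hyperbolic, $d=\dim E^u$, and each $E_j/E_{j-1}$ is a line.

\subsection{Smoothness along typical leaves}
\begin{Prop}\label{PropLeaf}
For $\mu$-a.e. $x$ we have $W^u(x)\subset\Lambda$, and $v(x,\cdot)\colon W^u(x)\to E^u$ is a bijection whose inverse $\phi_x$ is $C^\infty$.
\end{Prop}

\begin{proof}
Ruelle's inequality gives
$$\ent(a,\cI)+\ent(L)\leq\ent(a,\mu)\leq\sum_j\chi_j=\ent(L).$$
So Pesin's formula holds. By \cite[Theorem A and Corollary 6.1.4]{LY1}, the conditional measures on atoms of $\xi$ are equivalent to leaf volume. In particular $W^u(x)\subset\Lambda$. Also $\ent(a,\cI)=0$, so by Lemma \ref{LmEntropy}, $\cI$-measurable functions are a.e. constant on a.e. leaf.

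Fix a typical $y$ over $x$. Take linear coordinates $w_j$ on $V_x$ adapted to the flag $V_j(y)$, and coordinates on $E^u$ adapted to the flag $E_j(y)$. Proposition \ref{PropMain} holds on the atoms of every $\eta^j_{-\tau}$ by equivariance. By Fubini's theorem, the $j$-th coordinate of $v(x,H_x^{-1}w)$ is a.e. equal to
$$\lambda_j(w_{j+1},\ldots,w_d)\,w_j+b_j(w_{j+1},\ldots,w_d),$$
with $\lambda_j\neq0$ and $b_j$ measurable. Such a triangular map is an isomorphism of Lebesgue measure classes. Let $\Phi_x\colon E^u\to V_x$ be its a.e. inverse.

Let $L^0(E^u)$ be the space of measurable functions, with local convergence in measure. Let $\cV_x\subset L^0(E^u)$ consist of the functions $Q\circ\Phi_x$, where $Q$ is a polynomial of weight at most $\max_j\chi_j$. This space has finite dimension, and sub-resonance maps preserve the class of such $Q$. So Lemma \ref{LmU} and \eqref{Eqv} give $\cV_{ux}=\cV_x$. Hence $\cV_{x'}=\cV_x$ for a.e. $x'\in W^u(x)$. On the other hand,
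$$\Phi_{x'}=H_{x'}H_x^{-1}\circ\Phi_x(v(x,x')+\cdot),$$
so $\cV_{x'}$ is the translate of $\cV_x$ by $v(x,x')$. Thus $\cV_x$ is invariant under almost all translations, and so under all of them.

The resulting finite dimensional representation of $E^u$ is continuous, hence smooth. For $g\in\cV_x$ and a basis $(g_i)$, we get $g(z+z')=\sum_i m_i(z')g_i(z)$ a.e., with smooth $m_i$. Fixing a typical $z$ shows that $g$ agrees a.e. with a smooth function. So $\Phi_x$ has a smooth version. Put $\phi_x=H_x^{-1}\circ\Phi_x$. Both compositions of $\phi_x$ and $v(x,\cdot)$ are continuous and equal to the identity a.e., hence everywhere.
\end{proof}

\subsection{Finiteness of typical fibers}\label{SSFibers}
Let $\Lambda_0$ be the set of points of $\Lambda$ that are isolated in their fibers under $h$. It is a $G$-invariant Borel set.

\begin{Lm}\label{LmIsolated}
Every $G$-invariant probability measure on $\Lambda$ gives full measure to $\Lambda_0$.
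\end{Lm}

\begin{proof}
We may assume that the measure is ergodic. We use two estimates. First, $h$ is H\"older, say with exponent $\vartheta$. Indeed, the orbits of two points at distance $\delta$ stay close for a time comparable to $|\log\delta|$ in both directions, and $L$ is hyperbolic. Second, let $\ell(x)$ be the Lipschitz constant of $\phi_x$ on the unit ball. Since $\phi_{ax}=a\circ\phi_x\circ L^{-1}$, we have $\ell(ax)\leq C\ell(x)$. So $\ell(a^nx)=e^{o(n)}$ a.e.

Take Pesin charts (see \cite{BP}) whose sizes and distortions vary at a small rate $\eps$. Fix $\chi_0>0$ smaller than the moduli of all exponents. Let $x$ be typical, and suppose that there are points $x'\neq x$ in its fiber arbitrarily close to $x$. Replacing $a$ by $a^{-1}$ if necessary, we may take them in the unstable cone of the chart at $x$.

The orbit of $x'$ stays in the unstable cones and moves away from that of $x$ until it leaves the charts. Let $n$ be the last time before it leaves the half-size charts. Then $n\to\infty$ as $x'\to x$. The distance to the local unstable manifold contracts during this time. So there is $z\in W^u_{\rm loc}(a^nx)$ with
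$$\mathrm{dist}(z,a^nx')\leq Ce^{-\chi_0n},\qquad\mathrm{dist}(z,a^nx)\geq C_x^{-1}e^{-2\eps n}.$$
Since $h(a^nx')=h(a^nx)$, the first inequality gives $|v(a^nx,z)|\leq Ce^{-\vartheta\chi_0n}$. Hence $\mathrm{dist}(z,a^nx)\leq C\ell(a^nx)e^{-\vartheta\chi_0n}$. If $2\eps<\vartheta\chi_0$, this contradicts the second inequality for large $n$.
\end{proof}

\begin{Prop}\label{PropFibers}
There is an integer $q\geq1$ such that $h^{-1}(\zeta)$ has exactly $q$ points for a.e. $\zeta\in\T^N$.
\end{Prop}

\begin{proof}
The analytic set $h(\Lambda\setminus\Lambda_0)$ is invariant under $\iota(U)$, so it is null or conull. Suppose that it is conull. A measurable section then lifts Haar measure to $\Lambda\setminus\Lambda_0$. Averaging over F\o lner sets of $G$, we obtain measures $\mu_n$ on $\Lambda\setminus\Lambda_0$ that project to Haar measure and converge to an invariant measure $\mu$.

By Lemma \ref{LmIsolated}, there are $r>0$ and a compact set $K\subset\Lambda_0$, with $\mu(K)>0$ and diameter less than $r$, whose points are $2r$-isolated in their fibers. If $O$ is the open $r$-neighborhood of $K$, then $K=O\cap h^{-1}(hK)$. Choose a continuous $g$ with $1_K\leq g\leq1_O$. Then
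$$0=\mu_n(K)=\int g\cdot(1_{hK}\circ h)\,d\mu_n\ \longrightarrow\ \int g\cdot(1_{hK}\circ h)\,d\mu=\mu(K).$$
The convergence holds because all these measures have the same image under $h$, so that $1_{hK}$ can be approximated in $L^1(\T^N)$ by continuous functions. This is a contradiction.

Thus almost every fiber is compact and discrete. Its cardinality is invariant under $\iota(U)$, hence a.e. constant.
\end{proof}

\subsection{Uniform estimates}
Integrating the counting measures of the fibers gives a finite $G$-invariant measure. We apply Proposition \ref{PropLeaf} to its ergodic components. It follows that a.e. $\zeta\in\T^N$ is \emph{regular} in the following sense: its fiber has $q$ points, $\phi_x$ is defined at each of them, and the fiber over $\zeta+z$ has $q$ points for a.e. $z\in E^u$.

For regular $\zeta$, the $q$ maps $\phi_x$ have disjoint images, since $h$ is injective on each of these leaves. They exhaust the fiber over $\zeta+z$ for a.e. $z$. By continuity and connectedness, every continuous lift of $z\mapsto\zeta+z$ is one of them. In particular, if $u\in U^-$ and both $h(x)$ and $h(ux)$ are regular, then
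\begin{equation}\label{EqPhi}
\phi_{ux}=u\circ\phi_x.
\end{equation}

\begin{Prop}\label{PropUniform}
For each $r$, the derivatives of order $r$ of the maps $\phi_x$ at $0$ are bounded uniformly over almost all $\zeta$ and all $x\in h^{-1}(\zeta)$.
\end{Prop}

\begin{proof}
Embed $X$ in a Euclidean space, and extend the diffeomorphisms involved to compactly supported smooth maps. For $\delta>0$ and regular $\zeta$, put
$$\cN(\zeta)=\max_{x\in h^{-1}(\zeta)}\ \sup_{|z|\leq\delta}\|D^r\phi_x(z)\|<\infty.$$
By interpolation, it suffices to bound $\cN$ for each large $r$ and some $\delta=\delta(r)$.

{\bf Step 1: a composition inequality.} Let $\psi$ be a smooth map from the ball of radius $\delta$ in $E^u$ to $X$, whose image has diameter $\omega$. For a smooth map $g$ we have, in supremum norms,
\begin{equation}\label{EqMoser}
\|D^r(g\circ\psi)\|\leq(\|Dg\|+C_1\omega)\|D^r\psi\|+C_2,
\end{equation}
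where $C_1=C_1(g,r)$ and $C_2=C_2(g,r,\delta)$. This is a form of Moser's inequality \cite{Mo}. To see it, use the interpolation inequality
$$\|D^i\psi\|\leq C_r\,\omega^{1-i/r}(\|D^r\psi\|+\omega\delta^{-r})^{i/r},\qquad1\leq i\leq r.$$
It bounds each term of the Fa\`a di Bruno formula with $l\geq2$ factors by $C\omega^{l-1}(\|D^r\psi\|+\omega\delta^{-r})$.

{\bf Step 2: contraction on average.} Take $r$ so large that $\theta^r(\|Da\|+1)\leq e^{-2}$, and let $C_1=C_1(a,r)$. Let $\omega(\zeta)$ be the largest diameter of the image of the $\delta$-ball under $\phi_x$, $x\in h^{-1}(\zeta)$. From $\phi_{ax}=a\circ\phi_x\circ L^{-1}$ we get
$$\cN(L\zeta)\leq\theta^r(\|Da\|+C_1\omega(\zeta))\,\cN(\zeta)+C_2.$$
The coefficient is at most $e^{-2}$ when $\omega(\zeta)\leq1/C_1$. It is always at most a constant $e^{b_0}$ independent of $\delta$.

If $h^{-1}(\zeta_0)$ is finite, then every connected subset of the preimage of a small neighborhood of $\zeta_0$ has diameter at most $1/C_1$. By Proposition \ref{PropFibers}, for small $\delta$ the inequality $\omega\leq1/C_1$ holds at all regular points of an open set $O\subset\T^N$, whose measure is as close to $1$ as we wish. So we can fix $\delta$ and a real trigonometric polynomial $b$ with $b\geq-2$ everywhere, $b\geq b_0$ off $O$, and $\int b\leq-1$. Then $\cN(L\zeta)\leq e^{b(\zeta)}\cN(\zeta)+C_2$.

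Put $S_n(\zeta)=\sum_{l=1}^nb(L^{-l}\zeta)$. For a.e. $\zeta$ we have $S_n(\zeta)\to-\infty$, and $\cN(L^{-n}\zeta)$ is bounded along a subsequence by recurrence. Iterating the inequality, we obtain
\begin{equation}\label{EqSum}
\cN(\zeta)\leq C_2\sum_{n\geq0}e^{S_n(\zeta)}\qquad\text{for a.e. }\zeta.
\end{equation}

{\bf Step 3: moving by $U^-$.} By Lemma \ref{LmSteer}, there is a constant $C_3$ with the following property. For \emph{every} $\zeta$, a set of positive measure of vectors $u$ in the unit ball of $U^-$ satisfies $S_n(\zeta+\iota u)\leq C_3-n/2$ for all $n$. By Fubini's theorem, for a.e. $\zeta$ we can choose such a $u$ for which $\zeta+\iota u$ is regular and satisfies \eqref{EqSum}. Then $\cN(\zeta+\iota u)$ is bounded by a constant. By \eqref{EqPhi}, and by \eqref{EqMoser} for the inverse of $u$, so is $\cN(\zeta)$.
\end{proof}

\section{Proof of the Theorems}\label{SProofs}

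\begin{proof}[Proof of Theorem \ref{ThmFlow}]
Part (1) is Proposition \ref{PropDim} for $a$ and $a^{-1}$. Assume that $\dim X=N$.

For $g\in C^\infty(X)$, the function $\hat g(\zeta)=\sum_{x\in h^{-1}(\zeta)}g(x)$ is defined a.e. and bounded. For regular $\zeta$ we have $\hat g(\zeta+z)=\sum_xg(\phi_x(z))$ for a.e. $z\in E^u$. By Proposition \ref{PropUniform}, the distributional derivatives of $\hat g$ along $E^u$ of all orders are bounded. By symmetry the same holds along $E^s$. So the Fourier coefficients of $\hat g$ decay faster than any power, and $\hat g$ agrees a.e. with a smooth function.

It follows that $\zeta\mapsto\sum_{x\in h^{-1}(\zeta)}\delta_x$ agrees a.e. with a weakly continuous family of measures $\mu_\zeta$. By continuity, this family is $G$-equivariant, and every $\mu_\zeta$ is a sum of $q$ unit masses in $h^{-1}(\zeta)$. The set of $\zeta$ for which these masses sit at distinct points is open, nonempty and invariant under $\iota(U)$. So it is all of $\T^N$.

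Locally, the $q$ points thus define continuous sections of $h$. They are smooth, as one sees by taking for $g$ a coordinate function times a cutoff. By invariance of domain, the union of the supports of the $\mu_\zeta$ is open in $X$. It is also compact, so it equals $X$. Hence $\Lambda=X$, and $h$ is a covering map with smooth local inverses.

These inverses are open maps, so by Sard's theorem their regular points are dense. The set of $\zeta$ at which all $q$ of them are regular is therefore nonempty. It is open and invariant, so it is $\T^N$. Thus $h$ is a local diffeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Apply Theorem \ref{ThmFlow} to the suspension of $\Lambda$, the model \eqref{EqModel}, and the map $\hat h[t,x]=(t,h(x)+\brho t)$. The suspension of an ergodic measure is ergodic. The exponents of $a$ are those of $B$ together with those of $f$, and the exponents of $L$ are those of $B$ together with those of $A$. This gives (1). If $\dim M=N$, then $\hat h$ is a smooth covering map over the identity of $\T^k$. Restricting it to the fiber over $0$ gives (2).
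\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmHomotopy}]
Let $\hat h$ and $D$ be given by Proposition \ref{PropSemi}. Apply Theorem \ref{ThmFlow} with $\Lambda=\mathrm{supp}\,\hat\mu$, using $U^\pm$ in case (1) and $U_0^\pm$ in case (2). We get $\dim M\geq N$.

If equality holds, then $\Lambda=X$ and $\hat h$ is a smooth covering map. The subgroup that we used acts minimally on the connected cover $X$. For $u$ in this subgroup and any $w\in\R^k$, commutativity gives
$$D(w,uy)-D(w,y)=D(u,wy)-D(u,y)=0.$$
So $D(w,\cdot)$ is constant, and it vanishes because its mean is zero. Hence $\hat h$ is equivariant under all of $\Z\ltimes_B\R^k$. Its restriction to the fiber over $0$ is the required map.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorMain}]
Take $\pi=\mathrm{id}$. We check that the ergodic measure $\mu$ has constant rotation. Let $\Delta_0$ be as in the proof of Proposition \ref{PropSemi}; its construction used only the linear data. The limit of $\Delta_0(np,x)/n$ exists a.e. and in $L^1$. By the cocycle identity it is $\Z^k$-invariant and additive in $p$. So it defines a bounded matrix function $Q(x)$ with zero mean, and $Q(fx)=AQ(x)A^{-1}$.

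The eigenvalues of $A$ have distinct moduli, so every bounded orbit of conjugation by $A$ is a fixed point. Thus $Q$ is $\al$-invariant, and $Q=0$ by ergodicity. Case (2) of Theorem \ref{ThmHomotopy} now applies. A smooth covering map homotopic to the identity is a diffeomorphism.
\end{proof}

\appendix

\section{An equidistribution lemma}

\begin{Lm}\label{LmSteer}
In the setting of Theorem \ref{ThmFlow}, let $b$ be a real trigonometric polynomial on $\T^N$ with $\int b\leq-1$. There is a constant $C$ such that for every $\zeta\in\T^N$, the set of $u$ in the unit ball of $U^-$ satisfying
$$S_n(\zeta+\iota u)=\sum_{l=1}^nb(L^{-l}(\zeta+\iota u))\leq C-n/2\quad\text{for all }n\geq0$$
has positive measure.
\end{Lm}

\begin{proof}
Choose $u$ at random with a smooth density $\varrho$ supported in the unit ball. Each nontrivial character occurring in $b$ restricts to $U^-$ as $e^{2\pi i\omega(u)}$, where $\omega$ is a linear form. It is nonzero because $\iota(U^-)$ is dense. So for $l\leq l'$, the mean of the product of the $l$-th and $l'$-th terms of $S_n-n\int b$ is bounded, uniformly in $\zeta$, by a finite sum of terms
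$$C\,\big|\hat\varrho\big((\omega-\omega'B^{-(l'-l)})B^{-l}\big)\big|,\qquad\omega,\omega'\neq0.$$
Since $B^{-1}$ expands $U^-$, these decay exponentially in $l'-l$. Hence $S_n-n\int b$ has second moment at most $Cn$.

By Chebyshev's inequality, $S_{l^2}>-3l^2/4$ has probability $O(l^{-2})$. For a suitable $l_0$ independent of $\zeta$, with probability at least $1/2$ this happens for no $l\geq l_0$. Between consecutive squares $S_n$ changes by $O(\sqrt n)$, and the lemma follows.
\end{proof}

\section{Affine actions and the nondegeneracy condition}

\begin{proof}[Proof of Proposition \ref{PropAffine}]
For a subspace $U\subset\R^k$, the set $\{(u,\brho u):u\in U\}$ is dense in $\T^{k+N}$ if and only if $m+\brho^{\mathsf t}n$ does not annihilate $U$ for any nonzero $(m,n)\in\Z^k\times\Z^N$. The annihilators of $U^+$ and $U^-$ are the contracting and expanding subspaces of $B^{\mathsf t}$. They contain no nonzero integer vector. This proves (1).

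For (2), the complexification of $U^\pm$ has a basis defined over the splitting field. Since $t$ is outside this field, if $m+t(n,0,\ldots,0)$ annihilates $U^\pm$, then so do $m$ and $(n,0,\ldots,0)$. Hence $m=0$ and $n=0$.

If $A$ is irreducible, then it is diagonalizable, and $U_0^\pm$ is a sum of copies of a nonzero $A$-invariant subspace. No nonzero integer vector annihilates such a subspace, since its images under $A^{\mathsf t}$ span $\R^N$. So the same argument applies to $U_0^\pm$.

Finally, the solutions of \eqref{EqCommute} form countably many affine spaces. Each is invariant under adding real multiples of $(\mathrm{Id},0,\ldots,0)$. In each of them, the condition that $m+\brho^{\mathsf t}n$ annihilate one of the subspaces above therefore defines a proper, possibly empty, affine subspace. The union of these over all $(m,n)\neq0$ has measure zero.
\end{proof}

\end{document}
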